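\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.75]{geometry}
\usepackage{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\LARGE The Hohenberg--Kohn theorem for\\[2mm] orbital-optimized variational models}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
We study the inverse problem of density functional theory for approximate ground states. The energy of $N$ electrons is minimized over a restricted set of trial states, and we ask whether the density of a minimizer determines the external potential up to a constant. We prove that it does for every set of trial states which is invariant under rotations of the orbitals, with Coulomb repulsion and external potentials in $L^{3/2}+L^\infty$. This covers Hartree--Fock, multiconfiguration, geminal and orbital-optimized configuration interaction models, with finitely or infinitely many orbitals. A constrained minimizer need not solve the many-body Schr\"odinger equation. We show instead that it solves a vector-valued Schr\"odinger equation in $\R^3$ whose Lagrange multiplier is a semibounded operator, and we prove a Carleman estimate which is uniform in this operator.

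\tableofcontents

\section{Introduction}

We consider $N$ electrons in an external potential $v$, interacting through an even potential $w$. The energy of a state $\Psi$ is
\[
\cE_v(\Psi):=\int_{\R^{3N}}\sum_{j=1}^N|\nabla_j\Psi|^2+\Big(\sum_{j=1}^N v(x_j)+\sum_{i<j}w(x_i-x_j)\Big)|\Psi|^2\,dx .
\]
States have finite kinetic energy, and they may be pure or mixed (see Section \ref{sec-states}). Throughout the paper $v$ and $w$ belong to the space $\cV$ of real functions in $L^{3/2}(\R^3)+L^\infty(\R^3)$.

A variational method of electronic structure theory is specified by a set $\cM$ of trial states. Its direct problem is to find $\Psi\in\cM$ with
\[
\cE_v(\Psi)=E_\cM(v):=\inf_{\cM}\cE_v .
\]
The measured quantity is the density of the minimizer,
\[
\rho_\Psi(x):=N\int_{\R^{3N-3}}|\Psi(x,x_2,\dots,x_N)|^2\,dx_2\cdots dx_N .
\]
Adding a constant to $v$ does not change the minimizers. The inverse problem is whether this is the only ambiguity:

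\medskip
\textbf{Q:} \emph{If minimizers of $\cE_{v_1}$ and $\cE_{v_2}$ over $\cM$ have the same density, is $v_1-v_2$ constant?}
\medskip

When $\cM$ contains all states, this is the question of Hohenberg and Kohn \cite{HK64}. Their argument first shows that the two potentials share a minimizer, and then subtracts the two Schr\"odinger equations which it solves. The first step works for any $\cM$. The second does not, because a constrained minimizer is in general not an eigenfunction. For the same reason, unique continuation theorems for the many-body Schr\"odinger equation cannot be applied to it.

We use only the variations of $\Psi$ which come from changing its orbitals. The first variation shows that $v_1-v_2$ commutes with the one-particle density matrix $\gamma_\Psi$. It also gives an equation
\begin{equation}\label{intro-eq}
(-\Delta+A)\Psi=\cW\Psi\qquad\text{in }\R^3,
\end{equation}
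where $\Psi$ is viewed as a Hilbert space valued function of $x_1$ alone. Here $\cW$ acts pointwise in $x_1$, and the Lagrange multiplier $A$ is an unknown, possibly unbounded operator independent of $x_1$. The second variation shows that one can take $A\geq0$. If $v_1-v_2$ were not constant, we could cut $\Psi$ along one of its level sets and obtain a nonzero solution of \eqref{intro-eq} which vanishes on a set of positive measure. A unique continuation property (UCP) for \eqref{intro-eq} excludes this.

The only hypothesis on $\cM$ is that the orbitals are free to vary.

\begin{Def}\label{def-model}
Let $\mathfrak X$ be the set of skew-adjoint finite rank operators on $L^2(\R^3)$ with range in $H^1(\R^3)$. An \emph{orbital rotation} is a map $\Psi\mapsto (e^X)^{\otimes N}\Psi$ with $X\in\mathfrak X$, acting trivially on spin. A \emph{model} is a non-empty set of states which is invariant under all orbital rotations.
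\end{Def}

Restricted, unrestricted and general Hartree--Fock determinants form models. So do multiconfiguration states with any prescribed list of configurations (for example CASSCF), antisymmetrized products of geminals, configuration interaction truncated at any level with an optimized reference, and matrix product states with optimized orbitals. A model need not be convex, closed or a manifold. We shall need one of the following two conditions:
\begin{itemize}
\item[(A1)] there is $C_w$ such that $\|wf\|_{L^2}\le C_w\|f\|_{H^1}$ for all $f\in H^1(\R^3)$;
\item[(A2)] the density matrix $\gamma_\Psi$ of the state under consideration has finite rank.
\end{itemize}
The Coulomb repulsion satisfies (A1) by Hardy's inequality. Every state built from finitely many orbitals satisfies (A2).

\begin{The}\label{main-theorem}
Let $\cM$ be a model and $v_1,v_2,w\in\cV$. For $k=1,2$ let $\Psi_k$ minimize $\cE_{v_k}$ over $\cM$. Assume that (A1) holds, or that $\Psi_1$ satisfies (A2). Then
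\[
\int_{\R^3}(v_1-v_2)(\rho_{\Psi_1}-\rho_{\Psi_2})\,dx\le0,
\]
and equality implies that $v_1-v_2$ is constant. In particular, $\rho_{\Psi_1}=\rho_{\Psi_2}$ implies that $v_1-v_2$ is constant.
\end{The}

The minimizers need not be unique. The theorem rests on the following property of each of them.

\begin{The}\label{irreducible}
Let $\cM$ be a model and $v,w\in\cV$. Let $\Psi$ minimize $\cE_v$ over $\cM$, and assume (A1) or (A2). If $B\subset\R^3$ is measurable and multiplication by $1_B$ commutes with $\gamma_\Psi$, then $B$ or its complement has measure zero. In particular, $\rho_\Psi>0$ almost everywhere.
\end{The}

\subsection{Motivation and connection to the literature}

Lieb \cite{Li83} formulated density functional theory for potentials in $\cV$, and pointed out that the Hohenberg--Kohn argument depends on unique continuation. We refer to \cite{La18} and \cite[Appendix A]{LLS19} for discussions of this point. Garrigue \cite{Ga18} proved the required many-body UCP for $v,w\in L^p_{\rm loc}$ with $p>2$, and observed in \cite{Ga19} that the integral condition of Theorem \ref{main-theorem} can replace equality of the densities. Csirik \cite{Cs26} recently extended the method to the Pauli--Fierz Hamiltonian. All these results concern exact eigenfunctions. The set of all states is a model, so Theorem \ref{main-theorem} includes the unconstrained statement for Coulomb systems with $v\in\cV$, but our subject is the constrained problem.

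Constrained problems occur within density functional theory itself. Generalized Kohn--Sham theory \cite{SGVML96}, which underlies hybrid functionals, reproduces a density by a partly interacting system of Slater determinants. Theorem \ref{main-theorem} shows that the local potential of such a system is unique up to a constant. Potentials are also computed by maximizing $E(v)-\int v\rho$ with $E$ given by an approximate method (see \cite{HT22}), and Corollary \ref{cor-concave} gives the corresponding strict concavity for variational methods. Minimizers are known to exist for neutral and positively charged molecules in Hartree--Fock theory \cite{LS77,Lio87} and in multiconfiguration theory \cite{Fr03,Le04}.

The closest earlier work on \textbf{Q} treats a single determinant. Payne \cite{Pa79} discussed a Hohenberg--Kohn theorem for unrestricted Hartree--Fock theory, and later arguments for Hartree--Fock densities appear in \cite{Fi04} and \cite[Section S3.2]{SP19}. We know of no earlier proof in the class $\cV$, and of no result for constrained correlated models.

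Several tools in the proof are classical. The first variation is the generalized Brillouin condition \cite{LB68}. For finitely many orbitals, the system \eqref{intro-eq} is a form of the multiconfiguration equations of \cite{Fr03,Le04}. Commutation of a potential with $\gamma_\Psi$ also appears in response theory \cite{Gi15}. Lions \cite{Lio87} used second order information to bound the multipliers in Hartree--Fock theory. For $A=0$, the $L^{6/5}\to L^6$ part of our Carleman estimate is due to Jerison and Kenig \cite{JK85}. We follow the approach through spherical harmonics of Jerison \cite{Je86}, and combine $L^p$ and $L^2$ norms as in \cite{KT01}. A nonnegative operator is kept in the principal part also in the $L^2$ Carleman estimate of \cite{Cs26}. The passage from a zero set of positive measure to a zero of infinite order is that of de Figueiredo and Gossez \cite{FG92}.

\subsection{Organization of the rest of the article}
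Section \ref{sec-prel} fixes notation and collects standard facts. In Section \ref{sec-fock} we compute the first and second orbital variations. Section \ref{sec-reduction} derives \eqref{intro-eq} and shows that the equation survives cutting along suitable sets. The Carleman estimate is proved in Section \ref{sec-carleman}. Section \ref{sec-proof} contains the UCP, the proofs of the main theorems and two corollaries.

\section{Preliminaries}\label{sec-prel}

\subsection{Vector-valued equations}
All Hilbert spaces are complex and separable, and inner products are antilinear in the first argument. For a function $u$ with values in a Hilbert space $\cH$, we write $|u|$ for its pointwise norm and $\|u\|_p$ for the $L^p$ norm of $|u|$. Since $|\nabla|u||\le|\nabla u|$, we have
\begin{equation}\label{sobolev}
\|u\|_6\le C\|\nabla u\|_2,\qquad \int|V||u|^2\,dx\le C_V\|u\|_{H^1}^2
\end{equation}
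for $u\in H^1(\R^3;\cH)$ and $V\in\cV$. The constant $C_V$ is unchanged when $V$ is translated.

\begin{Def}\label{def-solution}
Let $A\ge0$ be self-adjoint on $\cH$, $u\in H^1(\R^3;\cH)$ and $f\in L^{6/5}_{\rm loc}(\R^3;\cH)$. We write $(-\Delta+A)u=f$ if
\begin{equation}\label{weak}
-\Delta\langle e,u\rangle+\langle Ae,u\rangle=\langle e,f\rangle
\end{equation}
holds in the sense of distributions for every $e\in D(A)$.
\end{Def}

Let $P_n:=1_{[0,n]}(A)$. Then $P_nu$ solves the equation with right hand side $P_nf$, and $A$ is bounded on the range of $P_n$.

\begin{Rem}\label{core}
If also $u\in L^2(\R^3;D(A^{1/2}))$, it suffices to check \eqref{weak} for $e$ in a subspace of $D(A)$ which is a form core. Indeed, $\langle Ae,u\rangle=\langle A^{1/2}e,A^{1/2}u\rangle$, so after pairing with a test function each term is continuous in $e$ for the form norm.
\end{Rem}

\begin{Lem}[Energy inequality]\label{energy}
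If $(-\Delta+A)u=f$ and $\chi$ is a real, compactly supported Lipschitz function, then
\[
\|\nabla(\chi u)\|_2^2\le\big\||\nabla\chi|u\big\|_2^2+\int\chi^2|f||u|\,dx .
\]
\end{Lem}

\begin{proof}
Test the equation for $u_n:=P_nu$ with $\chi^2u_n$, coordinate by coordinate in an orthonormal basis of the range of $P_n$. Summing and taking real parts gives
\[
\|\nabla(\chi u_n)\|_2^2-\big\||\nabla\chi|u_n\big\|_2^2+\int\chi^2\langle u_n,Au_n\rangle\,dx=\re\int\chi^2\langle u_n,f\rangle\,dx .
\]
We drop the nonnegative term containing $A$ and let $n\to\infty$.
\end{proof}

\subsection{States and natural orbitals}\label{sec-states}
Let $q$ be the number of spin states and $\mathcal S:=(\mathbb C^q)^{\otimes N}\otimes\ell^2$. A \emph{state} is a function $\Psi\in H^1(\R^{3N};\mathcal S)$ with $\|\Psi\|_2=1$ which is antisymmetric under simultaneous permutations of positions and spin factors. The factor $\ell^2$ accounts for mixed states: the ensemble of pure states $\Psi_m$ with weights $p_m$ is represented by $\sum_m\sqrt{p_m}\,\Psi_m\otimes\delta_m$. All proofs below apply to bosons as well.

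Put $\cK:=L^2(\R^{3N-3};\mathcal S)$ and regard $\Psi$ as an element of $H^1(\R^3;\cK)$, the variable being $x=x_1$. Then $\rho_\Psi(x)=N|\Psi(x)|^2$. For $\phi\in L^2(\R^3)$ we define
\[
\Psi_\phi:=\int\overline{\phi(x)}\,\Psi(x)\,dx\in\cK,\qquad (\gamma_\Psi\phi)(x):=N\langle\Psi_\phi,\Psi(x)\rangle .
\]
The operator $\gamma=\gamma_\Psi$ is the spin-summed one-particle density matrix. It is nonnegative and has trace $N$. A system of \emph{natural orbitals} is an orthonormal basis $(\phi_i)_{i\in I}$ of $(\ker\gamma)^\perp$ with $\gamma\phi_i=N\sigma_i^2\phi_i$, $\sigma_i>0$. For any such system the vectors $e_i:=\sigma_i^{-1}\Psi_{\phi_i}$ are orthonormal, and
\begin{equation}\label{schmidt}
\Psi=\sum_{i\in I}u_ie_i,\qquad u_i:=\sigma_i\phi_i=\langle e_i,\Psi\rangle .
\end{equation}
We have $\sum_i\|u_i\|_{H^1}^2<\infty$, and the series converges in $H^1(\R^3;\cK)$. Moreover $e_i\in H^1(\R^{3N-3};\mathcal S)$. Let $\mathcal D$ be the linear span of the $e_i$, let $\cK_0$ be its closure, and let $Q$ be the orthogonal projection of $\cK$ onto $\cK_0$.

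Finally, write $W:=\sum_{j\ge2}w(x_1-x_j)$ and
\[
b_v(\Phi,\Phi'):=\int_{\R^{3N}}\langle\nabla_1\Phi,\nabla_1\Phi'\rangle+(v(x_1)+W)\langle\Phi,\Phi'\rangle\,dx .
\]
Applying \eqref{sobolev} in $x_1$ with the other variables fixed, we see that $b_v$ is a bounded Hermitian form on $H^1(\R^3;\cK)$. The same is true of the form defined by $|w(x_1-x_2)|$.

\subsection{Spherical harmonics}
Let $\Pi_k$ be the projection of $L^2(S^2)$ onto the spherical harmonics of degree $k$, and let $\nu_k:=k+\frac12$. We use Sogge's estimate \cite{So86} and its dual:
\begin{equation}\label{sogge}
\|\Pi_kh\|_{L^6(S^2)}\le C\nu_k^{1/6}\|h\|_{L^2(S^2)},\qquad \|\Pi_kh\|_{L^2(S^2)}\le C\nu_k^{1/6}\|h\|_{L^{6/5}(S^2)} .
\end{equation}

\section{The generalized Fock form}\label{sec-fock}

For $X\in\mathfrak X$, let $X_j$ denote $X$ acting in the variable $x_j$. It is bounded on $H^1(\R^{3N};\mathcal S)$, so the function $\epsilon_X(t):=\cE_v((e^{tX})^{\otimes N}\Psi)$ is smooth.

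\begin{Def}
A state $\Psi$ is \emph{stationary} for $v$ if $\epsilon_X'(0)=0$ for all $X\in\mathfrak X$. It is \emph{stable} if in addition $\epsilon_X''(0)\ge0$ for all $X\in\mathfrak X$. It is \emph{admissible} if either it is stable and (A1) holds, or it is stationary and (A2) holds.
\end{Def}

A minimizer over a model is stable. This is the only way in which Definition \ref{def-model} will be used.

\begin{Lem}[Orbital variations]\label{variations}
With $w_{12}:=w(x_1-x_2)$, we have $\epsilon_X'(0)=2N\re b_v(X_1\Psi,\Psi)$ and
\begin{equation}\label{second}
\begin{split}
\frac{\epsilon_X''(0)}{2N}&=\re b_v(X_1^2\Psi,\Psi)+b_v(X_1\Psi,X_1\Psi)\\
&\quad+(N-1)\re\int w_{12}\big(\langle X_1X_2\Psi,\Psi\rangle+\langle X_1\Psi,X_2\Psi\rangle\big)\,dx .
\end{split}
\end{equation}
\end{Lem}

\begin{proof}
The function $F(t_1,\dots,t_N):=\cE_v(e^{t_1X_1}\cdots e^{t_NX_N}\Psi)$ is symmetric. Hence $\epsilon_X'(0)=N\partial_1F(0)$ and $\epsilon_X''(0)=N\partial_1^2F(0)+N(N-1)\partial_1\partial_2F(0)$. Since $e^{t_jX_j}$ is unitary in $x_j$, a term of the energy whose potential or gradient does not involve $x_j$ is independent of $t_j$. Thus $F(t,0,\dots,0)$ differs from $b_v(e^{tX_1}\Psi,e^{tX_1}\Psi)$ by a constant, and only the term with $w_{12}$ contributes to $\partial_1\partial_2F$. Differentiating gives the formulas.
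\end{proof}

We define the \emph{generalized Fock form} of $\Psi$ by
\[
\cF_v(\eta,\phi):=b_v(\eta\Psi_\phi,\Psi),\qquad \eta,\phi\in H^1(\R^3).
\]
It is antilinear in $\eta$ and linear in $\phi$.

\begin{Lem}[Brillouin condition]\label{brillouin}
If $\Psi$ is stationary for $v$, then $\cF_v$ is Hermitian.
\end{Lem}

\begin{proof}
For $X=|\eta\rangle\langle\phi|-|\phi\rangle\langle\eta|$ we have $X_1\Psi=\eta\Psi_\phi-\phi\Psi_\eta$. Lemma \ref{variations} gives $\re\cF_v(\eta,\phi)=\re\cF_v(\phi,\eta)$. Replacing $\eta$ by $i\eta$ shows that the imaginary parts are opposite.
\end{proof}

The next lemma bounds $\cF_v$ from above by the density matrix. A bound by $\|\phi\|_2^2$ would not be enough, because the $\sigma_i$ tend to zero when $I$ is infinite.

\begin{Lem}[Upper bound]\label{upper}
If $\Psi$ is stable for $v$, there is a constant $C_0$ such that
\[
\cF_v(\phi,\phi)\le C_0\|\Psi_\phi\|_\cK^2\qquad\text{for all }\phi\in H^1(\R^3).
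\]
\end{Lem}

\begin{proof}
Fix $\eta\in C_c^\infty(\R^3)$ with $\|\eta\|_2=1$, and let $\eta_n:=\eta(\cdot-y_n)$ with $|y_n|\to\infty$. Then $\langle\eta_n,\phi\rangle\to0$ and $\|\Psi_{\eta_n}\|_\cK\to0$. We apply \eqref{second} to $X=|\eta_n\rangle\langle\phi|-|\phi\rangle\langle\eta_n|$ and let $n\to\infty$. In the norm of $H^1(\R^3;\cK)$,
\[
X_1\Psi=\eta_n\Psi_\phi+o(1),\qquad X_1^2\Psi=(X\eta_n)\Psi_\phi-(X\phi)\Psi_{\eta_n}=-\phi\Psi_\phi+o(1).
\]
Therefore the first term on the right of \eqref{second} tends to $-\cF_v(\phi,\phi)$. By the Cauchy--Schwarz inequality and the symmetry of $\Psi$,
\[
\Big|\int w_{12}\langle X_1\Psi,X_2\Psi\rangle\,dx\Big|\le\int|w_{12}||X_1\Psi|^2\,dx .
\]
Hence this term and $b_v(X_1\Psi,X_1\Psi)$ are both at most $C\|\eta\|_{H^1}^2\|\Psi_\phi\|_\cK^2+o(1)$, with $C$ independent of $\phi$.

For the remaining term, note that the operators $X$ are uniformly bounded from $L^2$ to $H^1$ and tend weakly to zero. So $X_1X_2\Psi$ is bounded in $H^1(\R^3;\cK)$ and tends weakly to zero in $L^2$. It therefore tends weakly to zero in $H^1(\R^3;\cK)$, and $\int w_{12}\langle X_1X_2\Psi,\Psi\rangle\,dx\to0$. The claim now follows from $\epsilon_X''(0)\ge0$.
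\end{proof}

\section{Reduction to a vector-valued Schr\"odinger equation}\label{sec-reduction}

In this section $\Psi$ is admissible for $v$, and a system of natural orbitals is fixed. Let $C_0$ be a real constant, to be chosen below. For $\Phi\in H^1(\R^3;\cK_0)$ we set
\[
(\cW\Phi)(x):=(C_0-v(x))\Phi(x)-Q\big(W(x,\cdot)\Phi(x)\big).
\]
Under (A1) the last term is defined for almost every $x$, since $\|W\Phi\|_2\le(N-1)C_w\|\Phi\|_{H^1}$. Under (A2) it is understood as the action on $\cK_0$ of the finite matrix
\[
W_{ij}(x):=\int_{\R^{3N-3}}W(x,x')\langle e_i(x'),e_j(x')\rangle\,dx' .
\]
This matrix is bounded uniformly in $x$, by \eqref{sobolev} and because $e_i\in H^1$. In both cases $\cW\Phi=f_1+f_2$, where
\begin{equation}\label{structure}
|f_1|\le V|\Phi|,\qquad \|\chi f_2\|_2\le K\|\chi\Phi\|_{H^1}
\end{equation}
for some $0\le V\in L^{3/2}_{\rm loc}$, some constant $K$, and all real compactly supported Lipschitz functions $\chi$. Indeed, under (A1) we take $f_1=(C_0-v)\Phi$, and under (A2) we take $f_2=0$.

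\begin{Pro}[Reduction]\label{reduction}
For a suitable $C_0$ there is a self-adjoint operator $A\ge0$ on $\cK_0$, having $\mathcal D\subset D(A)$ as a form core, such that $\Psi\in L^2(\R^3;D(A^{1/2}))$ and
\[
(-\Delta+A)\Psi=\cW\Psi .
\]
\end{Pro}

\begin{proof}
\textbf{Step 1.} Each $e\in\mathcal D$ equals $\Psi_\phi$ for a unique finite linear combination $\phi$ of natural orbitals. The antilinear functional $e'\mapsto b_v(\phi e',\Psi)$ is bounded on $\cK_0$, so there is a unique $\Lambda e\in\cK_0$ with
\[
b_v(\phi e',\Psi)=\langle e',\Lambda e\rangle\qquad\text{for all }e'\in\cK_0 .
\]
Since $\phi$ depends antilinearly on $e$, the map $\Lambda$ is linear. For $\eta\in H^1(\R^3)$ we have $\Psi_\eta\in\cK_0$, and Lemma \ref{brillouin} gives
\begin{equation}\label{EL}
b_v(\eta e,\Psi)=\cF_v(\eta,\phi)=\overline{\cF_v(\phi,\eta)}=\langle\Lambda e,\Psi_\eta\rangle=\int\overline\eta\,\langle\Lambda e,\Psi\rangle\,dx .
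\end{equation}
The choice $\eta=\phi$ shows that $\langle\Lambda e,e\rangle=\cF_v(\phi,\phi)$ is real, so $\Lambda$ is symmetric. It is bounded from above by a constant $C_0$. This follows from Lemma \ref{upper} if $\Psi$ is stable, and it is automatic if $\cK_0$ has finite dimension. We let $A$ be the Friedrichs extension of $C_0-\Lambda$, for which $\mathcal D$ is a form core.

\textbf{Step 2.} For a finite set $J\subset I$ put $\Psi^J:=\sum_{i\in J}u_ie_i$. The $u_i$ are orthogonal in $L^2$, and $\sigma_i^2\langle\Lambda e_i,e_i\rangle=\cF_v(\phi_i,\phi_i)=b_v(u_ie_i,\Psi)$. Hence
\[
\|A^{1/2}\Psi^J\|_2^2=\sum_{i\in J}\sigma_i^2\langle Ae_i,e_i\rangle=C_0\|\Psi^J\|_2^2-b_v(\Psi^J,\Psi)\le C\|\Psi^J\|_{H^1}\|\Psi\|_{H^1}.
\]
Since \eqref{schmidt} converges in $H^1(\R^3;\cK)$, it also converges in $L^2(\R^3;D(A^{1/2}))$. Identity \eqref{EL} is exactly \eqref{weak} with $u=\Psi$, $f=\cW\Psi$ and $e\in\mathcal D$. Remark \ref{core} completes the proof.
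\end{proof}

\begin{Lem}[Localization]\label{localization}
Let $B\subset\R^3$ be measurable, and suppose that $1_B\phi_i\in\{\phi_i,0\}$ for every $i\in I$. Then $\Phi:=1_B\Psi$ belongs to $H^1(\R^3;\cK_0)$ and solves $(-\Delta+A)\Phi=\cW\Phi$.
\end{Lem}

\begin{proof}
The function $\Phi$ is a subseries of \eqref{schmidt}, so it lies in $H^1(\R^3;\cK_0)$ and in $L^2(\R^3;D(A^{1/2}))$. By Proposition \ref{reduction},
\begin{equation}\label{component}
-\Delta u_i+\langle Ae_i,\Psi\rangle=\langle e_i,\cW\Psi\rangle .
\end{equation}
Thus $\Delta u_i\in L^{6/5}_{\rm loc}$, and elliptic regularity gives $u_i\in W^{2,6/5}_{\rm loc}$. The gradient of a Sobolev function vanishes almost everywhere on its zero set \cite[Lemma 7.7]{GT}. Using this twice, we get $\Delta u_i=0$ almost everywhere on $\{u_i=0\}$. As $u_i$ vanishes either on $B$ or on its complement, it follows that $\Delta(1_Bu_i)=1_B\Delta u_i$.

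We now multiply the almost everywhere identity \eqref{component} by $1_B$. Since $\cW$ acts pointwise, we obtain \eqref{weak} with $u=\Phi$, $f=\cW\Phi$ and $e=e_i$. Remark \ref{core} extends it to all $e\in D(A)$.
\end{proof}

\section{The Carleman estimate}\label{sec-carleman}

We know nothing about $A$ beyond its sign, so we need an estimate which is independent of it. In this section $C$ denotes absolute constants.

\begin{Pro}[Carleman estimate]\label{carleman}
Let $A\ge0$ be self-adjoint on $\cH$. Let $u\in H^1(\R^3;\cH)$ have compact support in $\R^3\setminus\{0\}$ and solve $(-\Delta+A)u=f_1+f_2$, with $f_1\in L^{6/5}$ and $f_2\in L^2$. Then for every integer $\tau\ge1$,
\begin{equation}\label{carl}
\big\||x|^{-\tau}u\big\|_6+\tau^{1/2}\big\||x|^{-\tau-1}u\big\|_2\le C\Big(\big\||x|^{-\tau}f_1\big\|_{6/5}+\tau^{-1/2}\big\||x|^{1-\tau}f_2\big\|_2\Big).
\end{equation}
\end{Pro}

Separation of variables reduces this to the following statement in one dimension.

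\begin{Lem}[Radial kernel]\label{kernel}
Let $\tau\ge1$ be an integer, $\nu\in\{\frac12,\frac32,\dots\}$, $\lambda\ge0$ and $\kappa(t):=(\nu^2+\lambda e^{-2t})^{1/2}$. Let $J$ be a bounded open interval. There is a real measurable kernel $G$ on $J\times J$ such that
\[
e^{\tau t}U(t)=\int_JG(t,s)\,e^{\tau s}(-U''+\kappa^2U)(s)\,ds
\]
for all $U\in W^{2,1}(J)$ with compact support, and such that, with $d:=|t-s|$,
\begin{equation}\label{kernel-bound}
|G(t,s)|\le\frac{C}{\tau+\kappa(t)}\exp\Big(-\frac16|\kappa(t)-\tau|\min(d,1)-\frac d8\Big).
\end{equation}
\end{Lem}

\begin{proof}
Fix $t$. It suffices to take $G(t,s)=e^{\tau(t-s)}g(s)$, where $g$ is any solution of $-g''+\kappa^2g=\delta_t$ in $J$. Note that $\kappa\ge\frac12$ and $-\kappa\le\kappa'\le0$.

\textbf{Case 1: $\kappa(t)>\tau+\frac14$.} Let $g\geq0$ be the Dirichlet Green function of $J$ with pole $t$, and put
\[
\bar g(s):=\frac1{\kappa(t)}\begin{cases}e^{-\kappa(t)(t-s)},&s\le t,\\[1mm] \exp\big(-\frac13\int_t^s\kappa\big),&s\ge t.\end{cases}
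\]
For $s<t$ we have $\bar g''=\kappa(t)^2\bar g\le\kappa(s)^2\bar g$. For $s>t$ we have $\bar g''\le(\kappa^2/9+\kappa/3)\bar g\le\kappa^2\bar g$. At $t$ the derivative of $\bar g$ jumps by $-\frac43$. Hence $-\bar g''+\kappa^2\bar g\ge\delta_t$, and $g\le\bar g$ by the maximum principle.

For $s<t$ this gives $G\le\kappa(t)^{-1}e^{-(\kappa(t)-\tau)d}$. For $s>t$ we use $\int_t^s\kappa\ge\kappa(t)(1-e^{-d})\ge\frac12\kappa(t)\min(d,1)$, and find
\[
G\le\kappa(t)^{-1}\exp\big(-\tau d-\tfrac16\kappa(t)\min(d,1)\big).
\]
Both bounds imply \eqref{kernel-bound}.

\textbf{Case 2: $\kappa(t)\le\tau+\frac14$.} Since $\nu\le\kappa(t)$ is a half-integer, $\nu\le\tau-\frac12$. For $s\ge t+1$ we then have
\[
\kappa(s)^2\le(1-e^{-2})(\tau-\tfrac12)^2+e^{-2}(\tau+\tfrac14)^2\le(\tau-\tfrac14)^2 .
\]
Let $S''=\kappa^2S$ with $S(t)=0$ and $S'(t)=1$, and take $g=-S\,1_{(t,\infty)}$. To the right of $t$ both $S$ and $S'$ are nonnegative. On any interval there on which $\kappa\le m$, we therefore have $(S'+mS)'\le m(S'+mS)$.

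We use this with $m_1:=\max(\kappa(t),\tau/2)$ on $[t,t+1]$, and with $m_2:=\min(m_1,\tau-\frac14)$ on $[t+1,\infty)$. Since $m_1\ge m_2\ge\tau/2$, we obtain for $s>t$
\[
|G(t,s)|=e^{-\tau d}S(s)\le\frac2\tau\exp\Big(-(\tau-m_1)\min(d,1)-\frac14(d-1)_+\Big).
\]
Finally $\tau-m_1\ge\frac12|\kappa(t)-\tau|-\frac12$ and $\tau+\kappa(t)\le3\tau$, which gives \eqref{kernel-bound}.
\end{proof}

\begin{Lem}[Summation over the degrees]\label{summation}
Let $\tau\ge1$, $L\ge0$, $0<\delta\le1$ and $\kappa_k:=(\nu_k^2+L)^{1/2}$. Then
\[
\sum_{k\ge0}\frac{\nu_k^{1/3}}{\tau+\kappa_k}\,e^{-\delta|\kappa_k-\tau|}\le C\delta^{-1/3}.
\]
\end{Lem}

\begin{proof}
If $\kappa_k>2\tau$, then $|\kappa_k-\tau|\ge\nu_k/2$. These terms contribute at most $\sum_k\nu_k^{-2/3}e^{-\delta\nu_k/2}\le C\delta^{-1/3}$.

There are at most $3\tau$ remaining indices. Group them according to the integer part $j\le2\tau$ of $\kappa_k$. A group consists of consecutive half-integers $\nu'\le\nu_k\le\nu''\le2\tau$ with $\nu''^2-\nu'^2\le2j+1\le5\tau$. Their sum is $\frac12(\nu''^2-\nu'^2)+\frac12(\nu'+\nu'')\le5\tau$. Consequently
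\[
\sum_{\kappa_k\le2\tau}\nu_ke^{-3\delta|\kappa_k-\tau|}\le C\tau\sum_je^{-3\delta|j-\tau|}\le C\tau/\delta .
\]
By H\"older's inequality, these indices contribute at most $\tau^{-1}(C\tau/\delta)^{1/3}(3\tau)^{2/3}\le C\delta^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{carleman}]
\textbf{Step 1.} Assume first that $u$ is scalar and $A=\lambda\ge0$. Write $x=e^{-t}\theta$ with $\theta\in S^2$, and put $U:=|x|^{1/2}u$ and $F_l:=|x|^{5/2}f_l$ for $l=1,2$. The equation becomes
\[
\big(-\partial_t^2-\Delta_{S^2}+\tfrac14+\lambda e^{-2t}\big)U=F_1+F_2 .
\]
In terms of $Y:=e^{\tau t}U$ and $Z_l:=e^{\tau t}F_l$, with norms taken on $\R\times S^2$, estimate \eqref{carl} reads
\begin{equation}\label{cylinder}
\|Y\|_6+\tau^{1/2}\|Y\|_2\le C\big(\|Z_1\|_{6/5}+\tau^{-1/2}\|Z_2\|_2\big).
\end{equation}
Choose $J$ so that $U$ has compact support in $J\times S^2$. Let $G_k$ be the kernel of Lemma \ref{kernel} for $\nu=\nu_k$, and for $k_0\geq0$ let $T(t,s):=\sum_{k\le k_0}G_k(t,s)\Pi_k$. Then
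\[
\sum_{k\le k_0}\Pi_kY(t)=\int_JT(t,s)\big(Z_1(s)+Z_2(s)\big)\,ds .
\]
Lemmas \ref{kernel} and \ref{summation} give
\[
\sup_k|G_k|\le C\tau^{-1}e^{-d/8},\qquad \sum_k\nu_k^{1/3}|G_k|\le CM(d),\qquad M(d):=\min(d,1)^{-1/3}e^{-d/8}.
\]
By \eqref{sogge} and orthogonality, the norms of $T(t,s)$ between Lebesgue spaces on $S^2$ satisfy
\[
\|T\|_{6/5\to6}\le CM(d),\qquad\|T\|_{2\to2}\le C\tau^{-1}e^{-d/8},
\]
\[
\|T\|_{2\to6}^2=\|T\|_{6/5\to2}^2\le C\sum_k\nu_k^{1/3}|G_k|^2\le C\tau^{-1}M(d).
\]
Since $M(d)\le Cd^{-1/3}$, convolution with $M$ maps $L^{6/5}(\R)$ to $L^6(\R)$ by the Hardy--Littlewood--Sobolev inequality. Since $M^{1/2}\in L^{3/2}(\R)$, convolution with $M^{1/2}$ maps $L^{6/5}$ to $L^2$ and $L^2$ to $L^6$ by Young's inequality. Convolution with $e^{-d/8}$ is bounded on $L^2$. These four bounds prove \eqref{cylinder} for $\sum_{k\le k_0}\Pi_kY$, uniformly in $k_0$. We let $k_0\to\infty$ and use Fatou's lemma.

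\textbf{Step 2.} Suppose that $A$ has finite spectrum. We apply Step 1 to the coordinates of $u$ in an orthonormal basis of eigenvectors, square, and sum. This gives \eqref{carl}, because for any function $h$ with coordinates $h_m$ Minkowski's inequality yields
\[
\|h\|_6^2\le\sum_m\|h_m\|_6^2,\qquad\sum_m\|h_m\|_{6/5}^2\le\|h\|_{6/5}^2 .
\]
A bounded $A\geq0$ is a norm limit of operators $A'\ge0$ with finite spectrum. We add $(A'-A)u$ to $f_2$ and pass to the limit. For general $A$ we apply the bounded case to $P_nu$ and let $n\to\infty$.
\end{proof}

\section{Unique continuation and proof of the main theorems}\label{sec-proof}

\begin{Pro}[UCP from sets of positive measure]\label{ucp}
Let $A\ge0$ be self-adjoint on $\cH$, and let $\Phi\in H^1(\R^3;\cH)$ solve $(-\Delta+A)\Phi=f_1+f_2$, where $f_1,f_2$ satisfy \eqref{structure}. If $\Phi$ vanishes on a set of positive measure, then $\Phi=0$.
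\end{Pro}

\begin{proof}
\textbf{Step 1.} Let $x_0$ be a density point of the zero set $Z$ of $\Phi$. We translate it to the origin and write $B_r$ for the ball of radius $r$ around it. Choose $R\le1$ so that
\[
\beta:=\|V\|_{L^{3/2}(B_R)}+KR
\]
is below an absolute constant, small enough for the two absorptions that follow. Let $\chi$ be real, Lipschitz and supported in $B_R$. By \eqref{structure} and the inequalities of Sobolev and Poincar\'e,
\[
\int\chi^2|f_1+f_2||\Phi|\,dx\le\|V\|_{L^{3/2}(B_R)}\|\chi\Phi\|_6^2+K\|\chi\Phi\|_{H^1}\|\chi\Phi\|_2\le C\beta\|\nabla(\chi\Phi)\|_2^2 .
\]
We absorb this term in Lemma \ref{energy} and get
\begin{equation}\label{cacc}
\|\chi\Phi\|_{H^1}\le C\big\||\nabla\chi|\Phi\big\|_2 .
\end{equation}
Put $\mu(r):=\int_{B_r}|\Phi|^2$. For $2r\le R$, apply \eqref{cacc} to a cutoff which equals $1$ on $B_r$ and is supported in $B_{2r}$. This gives
\[
\|\Phi\|_{L^6(B_r)}^2+\|\nabla\Phi\|_{L^2(B_r)}^2\le Cr^{-2}\mu(2r),
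\]
and then, by H\"older's inequality,
\[
\mu(r)\le|B_r\setminus Z|^{2/3}\|\Phi\|_{L^6(B_r)}^2\le C\Big(\frac{|B_r\setminus Z|}{|B_r|}\Big)^{2/3}\mu(2r).
\]
The factor in front of $\mu(2r)$ tends to zero with $r$. Iterating, we find that $\mu(r)$, and hence also $\|\nabla\Phi\|_{L^2(B_r)}$, is $O(r^n)$ for every $n$.

\textbf{Step 2.} For small $\varepsilon>0$ let $0\leq\zeta\leq1$ be smooth, supported in $\{\varepsilon/2<|x|<R\}$ and equal to $1$ on $\{\varepsilon\le|x|\le R/2\}$. We take it independent of $\varepsilon$ outside $B_{\varepsilon}$, and with $|\nabla^l\zeta|\le C\varepsilon^{-l}$ in $B_\varepsilon$ for $l=1,2$. Then
\[
(-\Delta+A)(\zeta\Phi)=\zeta f_1+(\zeta f_2+h),\qquad h:=-2\nabla\zeta\cdot\nabla\Phi-(\Delta\zeta)\Phi .
\]
Let $\mathcal N$ be the left hand side of \eqref{carl} for $u=\zeta\Phi$. By H\"older's inequality,
\[
\big\||x|^{-\tau}\zeta f_1\big\|_{6/5}\le\|V\|_{L^{3/2}(B_R)}\,\mathcal N .
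\]
Using \eqref{structure} and \eqref{cacc} with $\chi=|x|^{1-\tau}\zeta$, we also have
\[
\tau^{-1/2}\big\||x|^{1-\tau}\zeta f_2\big\|_2\le CK\tau^{-1/2}\big\||\nabla\chi|\Phi\big\|_2\le CKR\,\mathcal N+CK\big\||x|^{1-\tau}|\nabla\zeta|\Phi\big\|_2 .
\]
We insert both bounds in \eqref{carl} and absorb $C\beta\mathcal N$. The result is
\[
\mathcal N\le C\big\||x|^{1-\tau}\big(|h|+K|\nabla\zeta||\Phi|\big)\big\|_2 .
\]
For fixed $\tau$, the contribution of $B_\varepsilon$ to the right hand side tends to zero with $\varepsilon$ by Step 1. The rest comes from $\{R/2\le|x|\le R\}$. Hence, with $C'$ independent of $\tau$,
\[
\big\||x|^{-\tau}\Phi\big\|_{L^6(B_{R/2})}\le C'(R/2)^{-\tau}.
\]
Letting $\tau\to\infty$, we conclude that $\Phi=0$ in $B_{R/2}$.

\textbf{Step 3.} The largest open set $O$ on which $\Phi$ vanishes almost everywhere is now known to be non-empty. Each of its points is a density point of $Z$, and $R$ can be chosen uniformly for $x_0$ in a bounded set. Thus $O$ is also closed, and $O=\R^3$.
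\end{proof}

We can now prove both theorems, in a form which needs only admissibility.

\begin{Pro}[Rigidity of admissible states]\label{rigidity}
Let $v_1,v_2,w\in\cV$, and let $\Psi$ be admissible for $v_1$.
\begin{itemize}
\item[(i)] If $1_B$ commutes with $\gamma_\Psi$, then $B$ or its complement has measure zero.
\item[(ii)] If $\Psi$ is also stationary for $v_2$, then $v_1-v_2$ is constant.
\end{itemize}
\end{Pro}

\begin{proof}
(i) The projection $1_B$ preserves each eigenspace of $\gamma=\gamma_\Psi$. We can therefore choose natural orbitals with $1_B\phi_i\in\{\phi_i,0\}$. By Lemma \ref{localization}, applied to $B$ and to its complement, both $1_B\Psi$ and $(1-1_B)\Psi$ satisfy the hypotheses of Proposition \ref{ucp} concerning the equation. If both sets had positive measure, both functions would vanish. This contradicts $\|\Psi\|_2=1$.

(ii) Put $v:=v_1-v_2$. From the definitions,
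\[
\cF_{v_1}(\eta,\phi)-\cF_{v_2}(\eta,\phi)=\frac1N\int v\,\overline\eta\,\gamma\phi\,dx .
\]
By Lemma \ref{brillouin} this form is Hermitian. Taking $\phi=\phi_i$, we get for all $\eta\in H^1(\R^3)$
\[
\sigma_i^2\int\overline\eta\,v\phi_i\,dx=\frac1N\int v\,\overline{\gamma\eta}\,\phi_i\,dx=\sum_{j\in I}c_j\langle\eta,\phi_j\rangle,\qquad c_j:=\sigma_j^2\int v\,\overline{\phi_j}\phi_i\,dx .
\]
By \eqref{sobolev} we have $|c_j|\le C_v\|u_j\|_{H^1}\|\phi_i\|_{H^1}$, so $(c_j)$ is square summable. It follows that $v\phi_i\in L^2$ and $\gamma(v\phi_i)=N\sigma_i^2\,v\phi_i$.

Thus multiplication by $v$ maps each eigenspace of $\gamma$ with positive eigenvalue into itself. These spaces have finite dimension and $v$ is real, so we can choose the natural orbitals with $v\phi_i=a_i\phi_i$, $a_i\in\R$. Fix one of these numbers $a$, and let $B:=\{v=a\}$. This set has positive measure. We have $1_B\phi_i=\phi_i$ if $a_i=a$ and $1_B\phi_i=0$ otherwise, so $1_B$ commutes with $\gamma$. By (i), $v=a$ almost everywhere.
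\end{proof}

\begin{proof}[Proof of Theorem \ref{irreducible}]
The minimizer is admissible, so Proposition \ref{rigidity} (i) applies. For $B=\{\rho_\Psi>0\}$ we have $1_B\gamma_\Psi=\gamma_\Psi=\gamma_\Psi1_B$ and $|B|>0$. Hence $\rho_\Psi>0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-theorem}]
We have
\[
\big(\cE_{v_1}(\Psi_1)-\cE_{v_1}(\Psi_2)\big)+\big(\cE_{v_2}(\Psi_2)-\cE_{v_2}(\Psi_1)\big)=\int(v_1-v_2)(\rho_{\Psi_1}-\rho_{\Psi_2})\,dx .
\]
Both brackets on the left are nonpositive, which proves the inequality. In the case of equality both vanish, so $\Psi_1$ minimizes $\cE_{v_2}$ as well as $\cE_{v_1}$ over $\cM$. It is then admissible for $v_1$ and stationary for $v_2$, and Proposition \ref{rigidity} (ii) shows that $v_1-v_2$ is constant.
\end{proof}

\begin{Cor}[Strict concavity]\label{cor-concave}
Let $\cM$ be a model, let $v_0,v_1,w\in\cV$ with $v_0-v_1$ not constant, and let $0<t<1$. Suppose that the infimum defining $E_\cM((1-t)v_0+tv_1)$ is attained at $\Psi$, and that (A1) or (A2) holds. Then
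\[
E_\cM((1-t)v_0+tv_1)>(1-t)E_\cM(v_0)+tE_\cM(v_1).
\]
\end{Cor}

\begin{proof}
The left hand side equals $(1-t)\cE_{v_0}(\Psi)+t\cE_{v_1}(\Psi)$. If the strict inequality failed, $\Psi$ would minimize both $\cE_{v_0}$ and $\cE_{v_1}$, contradicting Theorem \ref{main-theorem}.
\end{proof}

Hybrid methods add a functional $\mathcal G$ of the density to the energy. We say that $\mathcal G$ has derivative $g\in\cV$ at $\rho$ if $\mathcal G(\rho')=\mathcal G(\rho)+\int g(\rho'-\rho)\,dx+o(\|\rho'-\rho\|_{L^1\cap L^3})$. The Hartree energy and the Dirac exchange energy have such a derivative at the density of every state.

\begin{Cor}[Hybrid functionals]
Let $\cM$ be a model and $v_1,v_2,w\in\cV$. For $k=1,2$ let $\Psi_k$ minimize $\cE_{v_k}(\Psi)+\mathcal G(\rho_\Psi)$ over $\cM$. Suppose that $\Psi_1$ satisfies (A2), that $\rho_{\Psi_1}=\rho_{\Psi_2}$, and that $\mathcal G$ has a derivative $g\in\cV$ at this density. Then $v_1-v_2$ is constant.
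\end{Cor}

\begin{proof}
As in the proof of Theorem \ref{main-theorem}, $\Psi_1$ minimizes both functionals. Along an orbital rotation the density is $N|e^{tX_1}\Psi_1|^2$, which is a smooth curve in $L^1\cap L^3$. So $\Psi_1$ is stationary for $v_1+g$ and for $v_2+g$. By (A2) it is admissible, and Proposition \ref{rigidity} (ii) applies.
\end{proof}

\begin{Rem}
The invariance of $\cM$ cannot simply be dropped. If all states in $\cM$ are built from finitely many fixed orbitals $\psi_a$, then the energy depends on $v$ only through the numbers $\int v\,\overline{\psi_a}\psi_b\,dx$. An infinite dimensional space of bounded, compactly supported perturbations of $v$ then leaves every minimizer unchanged.
\end{Rem}

\begin{Rem}
We can now see why the second variation is needed. For an exact eigenfunction with energy $E$, the operator $-\Lambda$ is a compression of $H_{N-1}-E$, where $H_{N-1}$ is the Hamiltonian of the other electrons. Its lower bound is then automatic. For a constrained state with infinitely many orbitals, $\Lambda$ is only a Lagrange multiplier, and Lemma \ref{upper} is our sole source for its semiboundedness. Both Lemma \ref{energy} and Proposition \ref{carleman} use the sign of $A$.

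The proof does not cover states of infinite rank when $w\in\cV$ violates (A1). It also says nothing about non-variational methods such as standard coupled cluster theory.
\end{Rem}

\end{document}
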